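\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\fs}{f^{\#}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\gen}{\mathfrak{g}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}

\begin{document}

\title{\large\textbf{ENTROPY UNDER INTEGRABLE ORBIT EQUIVALENCE FOR SURFACE GROUPS AND FREE PRODUCTS}}
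\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Austin proved that integrable orbit equivalence preserves the entropy of amenable group actions, and asked what such an equivalence implies for hyperbolic lattices. We prove an entropy formula for all groups that are virtually free products of finitely generated amenable groups and closed surface groups. These include all lattices in the isometry group of the hyperbolic plane. The entropy $f$ in the formula is defined along a random spanning tree. It reduces to Kolmogorov--Sinai entropy for amenable groups and to Bowen's $f$-invariant for free groups. An integrable stable orbit equivalence with compression $c$ changes $f$ to $c(f+b\log c)$, where $b$ is the first $\ell^2$-Betti number. In particular, two finite-entropy Bernoulli shifts over any of these groups are integrably orbit equivalent only if they are isomorphic.

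The proof counts finite models of an action with a weight that depends on their genus. The main step carries a model across an orbit equivalence without increasing its topological complexity at all.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $G$ and $H$ are infinite finitely generated groups, and $|\cdot|$ denotes word length in either. A \textbf{$G$-system} $(X,\mu,T)$ is a measure-preserving action of $G$ on a standard probability space. Consider a free ergodic $G$-system $(X,\mu,T)$ and a free ergodic $H$-system $(Y,\nu,S)$. A \textbf{stable orbit equivalence} (\textbf{SOE}) between them is a bimeasurable bijection $\Phi:U\to V$, between subsets of positive measure, that matches the normalized measures and the restricted orbit relations. Its \textbf{compression} is $\nu(V)/\mu(U)$. The equation
\[\Phi(T^gx)=S^{\alpha(g,x)}\Phi(x)\]
defines a partial cocycle $\alpha$, and $\Phi^{-1}$ defines another. We use the terminology of Austin~\cite{Aus}.
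\begin{itemize}
\item $\Phi$ is an \textbf{SSOE$_1$} if $\alpha$ extends to a cocycle $G\times X\to H$ with $\int|\alpha(g,x)|\,d\mu<\infty$ for every $g$, and likewise for $\Phi^{-1}$. If also $U$ and $V$ have full measure, then $\Phi$ is an \textbf{integrable orbit equivalence}.
\item $\Phi$ is an \textbf{SOE$_\infty$} if $|\alpha(g,x)|\le C|g|$ for some constant $C$, and likewise for $\Phi^{-1}$.
\end{itemize}

All free ergodic actions of infinite amenable groups are orbit equivalent~\cite{OW}. Austin showed that either restriction above changes this picture: for amenable groups, it forces the ratio of the two Kolmogorov--Sinai entropies to equal the compression~\cite[Theorem A]{Aus}. He closed by asking whether SSOE$_1$ leads to any classification of actions of hyperbolic lattices, and whether his formula has analogs for the entropies of non-amenable groups.

There are three relevant lines of work. For lattices in $\mathrm{Isom}(\mathbf H^n)$ with $n\ge3$, Bader, Furman and Sauer~\cite[Theorem E]{BFS} describe integrable SOEs by a version of Mostow rigidity, which is unavailable when $n=2$. Kerr and Li~\cite{KL21} extended Austin's method to maximal sofic entropy for many non-amenable groups, and to cocycles of finite Shannon entropy. That method rests on sparse connected graphings, and these cannot exist when the first $\ell^2$-Betti number is positive~\cite{Gab02}. For free groups, Bowen and Lin~\cite{BL} proved that bounded orbit equivalence preserves the $f$-invariant of~\cite{Bow10a}. They count periodic points of subshifts of finite type, in a way that is special to free groups. None of these results covers closed surface groups, or free products such as $\mathbf Z^2*\mathbf Z^2$.

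\subsection{The entropy formula}

By a \textbf{surface group} we mean the fundamental group of a closed orientable surface of genus $\gen\ge2$. Call $G$ \textbf{basic} if
\[G=G_1*\cdots*G_m\qquad(m\ge1),\]
where each $G_j$ is a surface group or an infinite finitely generated amenable group. The virtually basic groups include all lattices in $\mathrm{Isom}(\mathbf H^2)$, and are closed under free products. Let $b(G)$ be the first $\ell^2$-Betti number. For a basic group it equals $m-1$ plus the sum of $2\gen-2$ over the surface factors. On passing to a subgroup of index $k$ it is multiplied by $k$.

An \textbf{observable} is a measurable map $\phi$ from $X$ to a finite set. Its Shannon entropy is $\rmH(\phi)$, and $\phi^K:=(\phi\circ T^g)_{g\in K}$ for finite $K\subseteq G$. A system is \textbf{finitely generated} if it has a generating observable.

The Cayley graph of a basic group has a random spanning tree $\omega$ that is a factor of the uniform Bernoulli shift $Z=\{0,1\}^G$ (Subsection~\ref{subs:trees}). Let $B_R(g)$ be the ball of radius $R$ about $g$ in this tree. For a generating observable $\phi$, put
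\begin{equation}\label{eq:FR}
F_R(\phi):=\mathbf E_\omega\Big[\rmH\big(\phi^{B_R(e)}\big)-\frac12\sum_{g\,\sim_\omega\, e}\rmH\big(\phi^{B_R(e)\cap B_R(g)}\big)\Big]
\end{equation}
and
\[f(\mu,T):=\lim_{R\to\infty}F_R(\phi)\in[-\infty,\infty).\]
If $G$ has a basic subgroup $G'$ of index $k$, put $f(\mu,T):=k^{-1}f(\mu,T^{|G'})$. Theorem B below justifies these definitions. Our main result is the following.

\begin{thmA}
Let $G$ and $H$ be virtually basic, and let $(X,\mu,T)$ and $(Y,\nu,S)$ be free, ergodic and finitely generated. Let $\Phi$ be an SOE between them with compression $c$. Suppose that $\Phi$ is an SSOE$_1$, or that $\Phi$ is an SOE$_\infty$ and both groups are hyperbolic. Then
\[f(\nu,S)=c\,\big(f(\mu,T)+b(G)\log c\big).\]
In particular, $f$ is invariant under integrable orbit equivalence.
\end{thmA}

For amenable groups this is Austin's formula. In the other cases, since $b(H)=c\,b(G)$ by~\cite{Gab02}, it says that $f/b-\log b$ is the same for the two systems.

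\begin{thmB}
Let $G$ be virtually basic. The quantity $f(\mu,T)$ exists for every finitely generated $G$-system and is independent of all the choices above. Moreover:
\begin{enumerate}
\item[(i)] it is Kolmogorov--Sinai entropy if $G$ is amenable, and Bowen's $f$-invariant if $G$ is free;
\item[(ii)] it is at most $\rmH(\phi)$ for every generating observable $\phi$, and for a Bernoulli shift with finite base it equals the base entropy;
\item[(iii)] it is additive under direct products of systems.
\end{enumerate}
\end{thmB}

Bernoulli shifts with equal base entropy are isomorphic~\cite{Sew22}, so these theorems have the following consequence.

\begin{cor}\label{cor:Bern}
Let $G$ be virtually basic: for instance, a surface group or any other lattice in $\mathrm{Isom}(\mathbf H^2)$. Two nontrivial Bernoulli shifts over $G$ with finite base entropy are integrably orbit equivalent if and only if they are isomorphic. A free action of a virtually basic group that is integrably orbit equivalent to such a shift has no generating observable whose Shannon entropy is less than the base entropy.
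\end{cor}

Some restriction on the cocycles is needed here. Over a free product of infinite amenable groups, all nontrivial Bernoulli shifts are orbit equivalent~\cite{Bow11}.

\subsection{Counting models by rank}

A model for $\phi$ is a labelled graph on $n$ vertices that locally resembles the Cayley graph labelled by $\phi$. A measurable orbit equivalence converts models for one system into models for the other, with $o(n)$ errors. Errors in the labels are harmless. Errors in the edges are not: an edge carries about $\log n$ bits, so $o(n)$ of them can outweigh the entropy that we want to measure.

We therefore attach to each graph $M$ an integer $\rho(M)$, its \textbf{rank}, which counts the edges that carry this much information. For a connected graph over a surface group, the rank is $n-1$ plus twice the genus. We give $M$ the weight $(\rme/n)^{\rho(M)}$, and let $\fs(\phi)$ be the exponential growth rate of the total weight of the models. The precise definitions are in Section~\ref{sec:rank}.

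\begin{thmC}[Counting formula]
If $G$ is basic and $\phi$ is a generating observable for a $G$-system, then $F_R(\phi)\to\fs(\phi)$.
\end{thmC}

The main work is a one-sided form of Theorem A. It is stated for orbit maps, which are the everywhere-defined versions of SOEs introduced in Section~\ref{sec:maps}.

\begin{thmD}[Transfer of models]
Let $G$ and $H$ be basic, and let $(X,\mu,T)$ and $(Y,\nu,S)$ be free systems with generating observables $\phi$ and $\psi$. Let $p:X\to Y$ be an integrable orbit map with compression $c$, and suppose that $\log|p^{-1}(p(x))|$ is integrable. Then
\[\fs(\psi)\ge c\,\big(\fs(\phi)+b(G)\log c\big).\]
\end{thmD}

The hypothesis on the fibres holds automatically if $G$ is not amenable (Lemma~\ref{lem:fibres}).

Here is the idea for surface groups. In a model, the cocycle identity fails around a few faces. Deleting a sparse tree in the dual graph merges all those faces into one, without changing the genus. The cocycle is then an exact homomorphism to $H$ from the fundamental group of a once-punctured surface. Its image defines a covering surface of no greater genus, on which we redraw the model. The stability theorem of Lazarovich, Levit and Minsky~\cite{LLM} keeps the redrawn model from collapsing, and integrability keeps it from growing.

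Several ingredients are borrowed. The sparse dual tree is a version of Austin's skeleta~\cite[Section 8]{Aus}. The plan of transporting finite models is that of~\cite{KL21,BL}, and the redrawing is in the spirit of Stallings~\cite{Sta}. The count of tree-like graphs behind~\eqref{eq:FR} follows Bowen~\cite{Bow10b} and Bordenave and Caputo~\cite{BC}. The factor $n^{2\,\mathrm{genus}}$ is familiar from the enumeration of maps; see~\cite{BuL}. For free groups, the subgroup formula used to define $f$ is due to Seward~\cite{Sew14}.

Sections~\ref{sec:back} to~\ref{sec:rank} are preparatory. Section~\ref{sec:AB} deduces Theorems A and B from Theorems C and D, which are proved in Sections~\ref{sec:dev} and~\ref{sec:CD}.

\section{Background from ergodic theory and group theory}\label{sec:back}

From now on systems need not be ergodic.

\subsection{Spanning trees and cost}\label{subs:trees}

Let $G$ be basic. Fix a finite generating set $\Sigma_j$ for each factor, using the standard $2\gen$ generators for a surface group. Let $\Sigma$ be their disjoint union, and let $\Sigma^\pm$ consist of these letters and their formal inverses. The Schreier graph of a left $G$-set has an edge from $v$ to $sv$ for each $s\in\Sigma$. The Cayley graph is the Schreier graph of $G$ itself. A path that reads $s_1,\dots,s_k$ \textbf{spells} $s_k\cdots s_1$. By the Kurosh subgroup theorem, finite-index subgroups of basic groups are basic.

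An \textbf{invariant spanning tree} over $(X,\mu,T)$ is a family of measurable sets $(X_s)_{s\in\Sigma}$ such that, for a.e.\ $x$, the edges from $g$ to $sg$ with $T^gx\in X_s$ form a spanning tree $\omega(x)$ of the Cayley graph. Such a tree is the same as a spanning tree in each coset of each factor. Every free system has one. For amenable factors this follows from hyperfiniteness~\cite{OW}. For surface factors it is proved in~\cite{CGMT}, by dualizing a one-ended spanning forest of the planar dual.

We use the following results of Gaboriau~\cite{Gab00,Gab02}. An invariant spanning tree over a free system satisfies
\begin{equation}\label{eq:cost}
\sum_{s\in\Sigma_j}\mu(X_s)=1+b(G_j)\qquad\hbox{and}\qquad\sum_{s\in\Sigma}\mu(X_s)=1+b(G),
\end{equation}
and $1+b(G)$ is the cost of the orbit relation. For a relation that preserves a finite measure, the cost minus the total mass is unchanged by restriction to a set that meets every class. Finally, an SOE with compression $c$ forces $b(H)=c\,b(G)$.

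\subsection{Almost actions}\label{subs:almost}

A \textbf{$\Sigma$-graph} $M$ is a finite vertex set with partial injections $\sigma_s$, $s\in\Sigma$. It has an edge $(v,s)$ from $v$ to $\sigma_sv$ whenever the latter is defined. Let $M_j$ be the graph with the same vertices and only the edges labelled by $\Sigma_j$. A \textbf{dart} is a pair $(v,s)$ with $s\in\Sigma^\pm$. The edge $(v,s)$ \textbf{pairs} the darts $(v,s)$ and $(\sigma_sv,s^{-1})$. For $g\in G$ we define $\sigma_g$ using a fixed word for $g$.

We work with sequences of finite families of $n$-vertex graphs, where $n\to\infty$ along some subsequence. \emph{All estimates $o(n)$ are uniform over the $n$th family.} We write $M\to G$ if, for each $R$, all but $o(n)$ vertices of $M$ have an $R$-ball isomorphic to that of the Cayley graph. This persists if we delete $o(n)$ edges. We often use that $o(n)$ objects can be chosen from among $O(n)$ in only $\rme^{o(n)}$ ways.

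We quote three facts.

\begin{enumerate}
\item[(F1)] \emph{Hyperfiniteness}~\cite{OW,Sch}. Suppose that $M\to G$ and $G_j$ is amenable. For each $\eps>0$ there is $k$ such that, for large $n$, one can cut $M_j$ into components of size at most $k$ by deleting at most $\eps n$ edges.

\item[(F2)] \emph{Flexible stability}~\cite[Theorem 1.1]{LLM}. Suppose that $2\gen$ permutations of an $n$-set satisfy the surface relation at all but $o(n)$ points. Then they agree, at all but $o(n)$ points, with an action of the surface group on a superset of size $n+o(n)$.

\item[(F3)] \emph{Counting covers.} Let $w$ be the surface relator. By Frobenius' formula, for $\pi\in\mathrm{Sym}(n)$ the equation $w(\sigma)=\pi$ has
\[n!^{2\gen-1}\sum_{\chi\ \mathrm{irreducible}}\frac{\chi(\pi)}{\chi(1)^{2\gen-1}}\]
solutions. This is at most $n!^{2\gen-1}\rme^{o(n)}$, and for $\pi=\mathrm{id}$ it is at least $n!^{2\gen-1}$. A uniformly random action of the surface group on $n$ points is transitive with probability tending to $1$~\cite{LS}. In such an action, each fixed nontrivial element has a bounded expected number of fixed points~\cite{MP}.
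\end{enumerate}

\section{Orbit maps and their fibres}\label{sec:maps}

Let $(X,\mu,T)$ and $(Y,\nu,S)$ be free. An \textbf{orbit map with compression $c$} is a measurable map $p:X\to Y$ with two properties. First, modulo null sets it induces a bijection from $T$-orbits to $S$-orbits. Second, $\nu(pE)=c\,\mu(E)$ whenever $p$ is injective on $E$. Its cocycle is defined by $p(T^gx)=S^{\alpha(g,x)}p(x)$, and $p$ is \textbf{integrable} if each $|\alpha(g,\cdot)|$ is integrable.

\begin{lem}\label{lem:extend}
In the setting of Theorem A, $\Phi$ and $\Phi^{-1}$ extend to integrable orbit maps with compressions $c$ and $1/c$.
\end{lem}

\begin{proof}
By symmetry it suffices to treat $\Phi$. Any measurable extension that respects orbits is piecewise of the form $S^h\Phi T^g$, so it has compression $c$. For an SSOE$_1$, use the extended cocycle to define $p(T^gu):=S^{\alpha(g,u)}\Phi(u)$ for $u\in U$.

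Now let $\Phi$ be an SOE$_\infty$ with an integer constant $C$, and let $H$ be hyperbolic. Give each orbit its word metric $d$. For $x\in X$ and $y$ in the corresponding $S$-orbit, put
\[r_x(y):=\sup_{u\in U\cap T^Gx}\big[d(y,\Phi u)-C\,d(x,u)\big].\]
This is finite because $\Phi$ is $C$-Lipschitz on orbits, and it tends to infinity with $y$. So it has finitely many minimizers, and we choose one of them measurably as $p(x)$. If $x\in U$ then $r_x(y)=d(y,\Phi x)$, so $p$ extends $\Phi$.

By hyperbolicity there is $\delta$ such that any $y,y'$ in one orbit have an approximate midpoint $y''$ with
\[d(y'',\cdot)\le\max\{d(y,\cdot),d(y',\cdot)\}-\tfrac12d(y,y')+\delta.\]
If $d(x,x')=1$ then $|r_x-r_{x'}|\le C$, and hence $r_x(px')\le r_x(px)+2C$. Take $y=px$ and $y'=px'$. Since $r_x(y'')\ge r_x(px)$, we obtain $d(px,px')\le4C+2\delta$. Thus the cocycle of $p$ is bounded.
\end{proof}

\begin{lem}\label{lem:fibres}
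If $G$ is basic, $b:=b(G)>0$, and $p$ is an integrable orbit map, then $\log|p^{-1}(p(x))|$ is integrable.
\end{lem}

\begin{proof}
We have $\int|p^{-1}(y)|\,d\nu=c$. Choose $\lambda$ with $\sum_h\rme^{-\lambda|h|}<\infty$, and let
\[u(y):=\sum_{h\in H}\rme^{-\lambda|h|}\,|p^{-1}(S^hy)|.\]
Then $u$ is integrable, and $\log u$ is $\lambda$-Lipschitz along orbits. It suffices to show that the nonnegative function $\theta:=\log u\circ p$ is integrable.

For $t>0$ let $A_t:=\{\theta>t\}$ and $Y_t:=\{\log u>t/2\}$, so that $\nu(Y_t)=O(\rme^{-t/2})$. Call an edge $(x,s)\in A_t\times\Sigma$ \textbf{internal} if $T^sx\in A_t$ and $\lambda|\alpha(s,x)|\le t/2$. In that case $p(x)$ and $p(T^sx)$ are joined by a path in $Y_t$. Let $\ell(t)$ be the measure of the non-internal edges in $A_t\times\Sigma$. A given edge contributes to $\ell(t)$ for a set of $t$ of length at most $3\lambda|\alpha(s,x)|$. Hence $\int\ell(t)\,dt<\infty$.

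Extend both systems by placing independent fair bits on the points of each $T$-orbit. The extension of $X$ is $X\times Z$, and it carries an invariant spanning tree $\omega$ that is independent of $X$. By~\eqref{eq:cost}, the internal edges of $\omega$ have measure
\[I\ge(1+b)\mu(A_t)-\ell(t).\]
In the extension of $Y$, consider the Schreier graph induced on the preimage of $Y_t$, for a generating set $\Sigma_H$. Let $Y'$ be the union of its components that contain a point above $p(A_t)$, with the measure induced by $\nu/c$. The correspondence of orbits defines a measure-preserving relation on $(X\times Z)\sqcup Y'$, whose cost is at least $1+b$. This relation is generated by the non-internal edges of $\omega$, the edges from $x$ to $p(x)$ for $x\in A_t$, and the Schreier edges inside $Y'$. Therefore
\[1+b\le(1+b-I)+\mu(A_t)+|\Sigma_H|\,\nu(Y_t)/c.\]
It follows that $b\,\mu(A_t)\le\ell(t)+|\Sigma_H|\,\nu(Y_t)/c$. Now integrate in $t$.
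\end{proof}

\section{Finite models and a notion of rank}\label{sec:rank}

In this section $G$ is basic.

\subsection{Rank and weight}

A $\Sigma$-graph $M$ is \textbf{admissible} if, for each amenable factor $G_j$, every component of $M_j$ is isomorphic to a subgraph of the Cayley graph of $G_j$. Subgraphs of admissible graphs are admissible.

Let $G_j$ be a surface factor. The standard cell structure of the surface has one vertex and one face, and it determines a cyclic order on $\Sigma_j^\pm$. Using this order at every vertex makes $M_j$ a ribbon graph. Its \textbf{faces} are the cycles of the following permutation of its darts: pass to the paired dart if there is one, and then take one step in the cyclic order. A face is \textbf{regular} if it has $4\gen$ darts, all paired, so that it reads the relator once. The \textbf{dual graph} has the faces as vertices, and each edge of $M_j$ joins the faces that contain its two darts.

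Adding or deleting an edge multiplies the face permutation by a transposition, so it merges two faces or splits one. In particular, deleting a forest of the dual graph merges the faces of each tree into one. It changes neither the other faces nor the components.

Filling the faces with discs gives a closed oriented surface. Let $\gamma_j$ be the sum of the genera of its components. For an amenable factor put $\gamma_j:=0$. Let $C_j$, $E_j$ and $D_j$ be the numbers of components, edges and faces of $M_j$.

\begin{dfn}
The \textbf{rank} and \textbf{weight} of an admissible graph $M$ with $n$ vertices are
\[\rho(M):=\sum_j\rho_j(M),\quad\hbox{where}\ \rho_j(M):=n-C_j+2\gamma_j,\qquad\wt(M):=(\rme/n)^{\rho(M)}.\]
The weight of a set of graphs, labelled or not, is the sum of their weights.
\end{dfn}

For a surface factor, Euler's formula gives
\begin{equation}\label{eq:Euler}
\rho_j=C_j+E_j-D_j.
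\end{equation}
So adding an edge raises the rank by $0$, $1$ or $2$, and deleting a dual forest leaves it unchanged. If $M\to G$ then $C_j=o(n)$ for all $j$, and a surface factor has $n-o(n)$ regular faces and $o(n)$ others. Hence
\begin{equation}\label{eq:rankasymp}
\rho(M)=(1+b(G))n+o(n).
\end{equation}

Let $\phi:X\to A$ be a generating observable. An \textbf{$(R,\eps)$-model} for $\phi$ is a pair $(M,\bx)$, where $M$ is an admissible graph on $[n]$ and $\bx\in A^n$, with the following property. The law of the labelled $R$-ball at a uniformly random vertex is within $\eps$, in total variation, of the law of the Cayley $R$-ball labelled by $g\mapsto\phi(T^gx)$. Define
\[\fs(\phi):=\inf_{R,\eps}\ \limsup_{n\to\infty}\frac1n\log\wt\{(R,\eps)\hbox{-models on }[n]\}.\]
A \textbf{model sequence} consists of nonempty sets $\M_n$ of $(R_n,\eps_n)$-models on $[n]$, where $R_n\to\infty$ and $\eps_n\to0$. Every model sequence satisfies $\limsup n^{-1}\log\wt(\M_n)\le\fs(\phi)$. If $\fs(\phi)>-\infty$, a diagonal argument gives one for which $n^{-1}\log\wt(\M_n)\to\fs(\phi)$.

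\subsection{Deleting and restoring edges}

The weight is designed to make the next lemma true.

\begin{lem}\label{lem:restore}
Let $N$ be an admissible graph on $[n]$ and let $k=o(n)$. The admissible graphs obtained by adding at most $k$ edges to $N$ have total weight at most $\rme^{o(n)}\wt(N)$.
\end{lem}

\begin{proof}
Let $M$ be such a graph and let $d:=\rho(M)-\rho(N)\le2k$. We show that $M$ is determined by $N$, a marking of at most $2k$ darts with symbols from a fixed finite set, and the far endpoints of at most $d$ marked darts. There are then at most $\rme^{o(n)}n^d$ graphs for each $d$, each of weight $(\rme/n)^d\wt(N)$, and the lemma follows. We treat the factors separately.

Suppose that $G_j$ is amenable. Specify $\rho_j(M)-\rho_j(N)$ new edges that join the components of $N_j$ into those of $M_j$. Each resulting component embeds in the Cayley graph, uniquely up to translation. So every other new edge is determined by its initial dart.

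Suppose that $G_j$ is a surface group. Among the new edges choose a maximal subset $\mathcal D$ that is a forest in the dual graph of $M_j$, and let $L:=M_j\setminus\mathcal D$. Then $\rho_j(L)=\rho_j(M)$. By maximality, each edge of $L\setminus N_j$ has both of its darts in one face of $L$. Hence each face of $L$, as a set of darts, is a union of faces of $N_j$. If it is a union of $q$ such faces, then the new edges within it reduce the number of components by at most $q-1$. Thus $C_j(N)-C_j(L)\le D_j(N)-D_j(L)$, and~\eqref{eq:Euler} gives
\[|L\setminus N_j|\le\rho_j(M)-\rho_j(N).\]
Specify these edges outright.

Each edge of $\mathcal D$ is a chord in the cyclically ordered darts of a face of $L$. Adding all these chords creates $|\mathcal D|$ new faces. Two crossing chords would together create none, so no two cross. Read each face from its least dart, and mark each end of a chord as opening or closing. These marks determine a non-crossing matching, and hence determine $\mathcal D$.
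\end{proof}

\begin{lem}[Gathering bad faces]\label{lem:gather}
Suppose that $M\to G$ and $G_j$ is a surface factor. Declare $o(n)$ faces of $M_j$ to be bad, and the rest good. Then one can delete $o(n)$ edges from $M_j$ so that, in each resulting component, all faces but at most one are good faces of $M_j$.
\end{lem}

\begin{proof}
Let $v(R)$ be the size of an $R$-ball in the dual of the planar Cayley graph of $G_j$. This grows exponentially. In the dual graph of $M_j$, all but $o(n)$ of the $R$-balls have size $v(R)$. So a maximal set of faces at mutual distances greater than $2R$ has at most $n/v(R)+o(n)$ members. Call these faces and the bad faces terminals.

Every face is within distance $2R$ of a terminal. So the terminals in one component are connected by steps of length at most $4R+1$. They therefore lie on one dual tree, and these trees can be chosen to have at most $(4R+1)(n/v(R)+o(n))$ edges in total. Delete those edges, and let $R\to\infty$ slowly.
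\end{proof}

\subsection{The total weight}

\begin{lem}\label{lem:total}
Any families of admissible graphs on $[n]$ with $M\to G$ have weight at most $\rme^{o(n)}$. There are such families, defined for all large $n$, with weight at least $\rme^{-o(n)}$.
\end{lem}

\begin{proof}
\emph{Upper bound.} The weight is a product over the factors, so we may assume that there is only one.

Let $G$ be amenable, and consider graphs with $C=o(n)$ components. Order the components in any of $C!$ ways. Explore each breadth-first from its least vertex, and list the vertices as they are found. This list and the set of $o(n)$ unpaired darts determine the graph, because positions in the Cayley graph tell us whether a paired dart leads to a vertex already found. So these graphs have weight at most $\rme^{o(n)}(n!/C!)(\rme/n)^{n-C}=\rme^{o(n)}$.

Let $G$ be a surface group. By Lemmas~\ref{lem:restore} and~\ref{lem:gather} it suffices to consider graphs $N$ with at most one irregular face in each component. Suppose that $N$ has $2\gen n-k$ edges, where $k=o(n)$. It can be completed to a tuple $\sigma$ of permutations in at least $n^k\rme^{-o(n)}$ ways. Each regular face gives a fixed point of $w(\sigma)$, so~\eqref{eq:Euler} yields
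\[\rho(N)\ge2\gen n-k-\mathrm{fix}(w(\sigma)).\]
Each $\sigma$ completes at most $\rme^{o(n)}$ of our graphs $N$, and $w(\sigma)$ moves only $o(n)$ points. At most $\binom n\ell n^\ell$ permutations move exactly $\ell$ points. Hence (F3) gives
\[\sum_Nn^{-\rho(N)}\le\rme^{o(n)}n^{-2\gen n}\sum_\sigma n^{\mathrm{fix}(w(\sigma))}\le\rme^{o(n)}n^{-2\gen n}\,n!^{2\gen-1}\,n^n=\rme^{-(2\gen-1)n+o(n)}.\]
The bound now follows from~\eqref{eq:rankasymp}.

\emph{Lower bound.} For an amenable factor, take a connected F\o lner set of size $k$. Use the graphs made of $q=\lfloor n/k\rfloor$ copies of it and fewer than $k$ isolated vertices. There are at least $n!/(q!\,k^q\,k!)$ of these, each of rank $q(k-1)$, so their weight is at least $\rme^{-o(n)}$. Let the F\o lner set improve slowly with $n$. For a surface factor, (F3) gives at least $\frac12n!^{2\gen-1}$ transitive actions whose graphs converge to the factor. Each has rank $(2\gen-1)n+1$, so their weight is also at least $\rme^{-o(n)}$.

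These families may be taken invariant under renumbering of the vertices. Choose a uniformly random member for each factor, independently. Given a nontrivial element of $G$ in normal form, follow its syllables from a fixed vertex. With probability $1-o(1)$ each syllable is defined and ends at a new vertex. So the union of the chosen graphs converges to $G$ in probability, and we may keep at least half of the choices.
\end{proof}

\begin{cor}\label{cor:iid}
We have $\fs(\phi)\le\rmH(\phi)$, and $\fs=0$ for the one-point system. If $\zeta$ is the coordinate observable of a Bernoulli shift with finite base, then in the product system
\[\fs(\phi,\zeta)=\fs(\phi)+\rmH(\zeta).\]
\end{cor}

\begin{proof}
Only $\rme^{n\rmH(\phi)+o(n)}$ labellings have the correct frequencies. So the first two assertions follow from Lemma~\ref{lem:total}. The same count for $\zeta$ gives `$\le$' in the last assertion. Conversely, add independent $\zeta$-labels to a member of a model sequence for $\phi$. By Chebyshev's inequality, the result is a model for $(\phi,\zeta)$ with probability $1-o(1)$. Hence at least $\rme^{n\rmH(\zeta)-o(n)}$ labellings work.
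\end{proof}

\section{Proof of the entropy formula using models}\label{sec:AB}

This section assumes Theorems C and D.

\begin{proof}[Proof of Theorem B]
\emph{Step 1: basic groups.} By Theorem C, $\lim F_R(\phi)=\fs(\phi)$, and this does not involve $\omega$. For a free system, apply Theorem D to the identity map in both directions. It shows that $\fs(\phi)$ does not depend on $\phi$, on the free decomposition, or on the generating sets. For other systems, first take the product with $Z$ and use Corollary~\ref{cor:iid}. That corollary also gives (ii), and (iii) is clear from~\eqref{eq:FR}.

Suppose that $G$ is amenable. Every sequence $M\to G$ is a sofic approximation, and sofic entropy along any approximation equals Kolmogorov--Sinai entropy~\cite{Bow12,KL13}. Apply this to the graphs with the most labellings in a model sequence. For fixed $(R,\eps)$, apply it also to the graphs with the fewest $(R,\eps)$-model labellings in the families constructed in Lemma~\ref{lem:total}. By that lemma, these two applications bound $\fs$ above and below by Kolmogorov--Sinai entropy.

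Suppose that $G$ is free with basis $\Sigma$, so that $\omega$ is the Cayley tree. Bowen's invariant is the limit of
\[(1-2|\Sigma|)\,\rmH\big(\phi^{B_R(e)}\big)+\sum_{s\in\Sigma}\rmH\big(\phi^{B_R(e)\cup B_R(s)}\big).\]
By submodularity of Shannon entropy, this lies between $F_{R+1}(\phi)$ and $F_R(\phi)$. This proves (i).

\emph{Step 2: finite extensions.} Let $G$ be basic, and let $(\tilde\mu,\tilde T)$ be a skew product on $X\times[l]$ with uniform measure on the fibres. Choose $\phi$ so that it determines the skewing cocycle on $\Sigma^\pm$. Adjoining the fibre coordinate to $\phi$ then adds exactly $\log l$ to $\rmH(\phi^K)$ for every nonempty connected $K$. So~\eqref{eq:FR} and~\eqref{eq:cost} give
\begin{equation}\label{eq:finext}
f(\tilde\mu,\tilde T)=f(\mu,T)-b(G)\log l.
\end{equation}

\emph{Step 3: finite-index subgroups.} Let $G'$ have index $k$ in a basic group $G$. We claim that $f(\mu,T^{|G'})=kf(\mu,T)$. Taking the product with $Z$ adds $k\log2$ to both sides, so we may assume that $T$ is free. Fix a transversal for $G/G'$. The map $(x,gG')\mapsto T^{g^{-1}}x$, with $g$ in the transversal, is an orbit map of compression $k$ from the $G$-system $X\times G/G'$ to the $G'$-system $X$. The map $x\mapsto(x,G')$ is one of compression $1/k$ in the other direction. Both have bounded cocycles and bounded fibres. Theorem D and~\eqref{eq:finext} give the claim.

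Any two finite-index subgroups have a finite-index intersection. So the claim makes $f$ well defined for virtually basic groups, and properties (i)--(iii) carry over.
\end{proof}

\begin{proof}[Proof of Theorem A]
Recall that $b(H)=c\,b(G)$. If $b(G)=0$ then both groups are amenable, and the result is~\cite[Theorem A]{Aus}. So suppose that $b(G)>0$. Lemma~\ref{lem:extend} gives integrable orbit maps in both directions.

If $G$ and $H$ are basic, then Lemma~\ref{lem:fibres} and Theorem D give
\[f(\nu,S)\ge c\big(f(\mu,T)+b(G)\log c\big)\quad\hbox{and}\quad f(\mu,T)\ge c^{-1}\big(f(\nu,S)-b(H)\log c\big).\]
Together these are the desired formula. This argument does not use ergodicity.

In general, let $G'$ and $H'$ be basic subgroups of indices $k$ and $l$. We proceed as in~\cite[Section 4]{Aus}. Let $\tilde X$ consist of the pairs $(x,O)$, where $O$ is one of the $l$ orbits of $H'$ in $S^Hp(x)$, and let $G'$ act on the first coordinate. Define the $H'$-system $\tilde Y$ symmetrically. By~\eqref{eq:finext},
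\[f(\tilde X)=k\big(f(\mu,T)-b(G)\log l\big),\qquad f(\tilde Y)=l\big(f(\nu,S)-b(H)\log k\big).\]
Send $(x,O)$ to $(S^hp(x),T^{G'}x)$, where $h$ is the member of a fixed transversal for which $S^hp(x)\in O$. This is an orbit map of compression $cl/k$. Its cocycle differs from that of $p$ by bounded factors, so it is integrable. There is a similar map in the other direction. The basic case now gives
\[f(\tilde Y)=\frac{cl}k\Big(f(\tilde X)+k\,b(G)\log\frac{cl}k\Big),\]
which simplifies to the stated formula.
\end{proof}

\section{Developments of labelled graphs}\label{sec:dev}

From now on $G$ and $H$ are basic. We first place an almost action inside a genuine action, which may be infinite.

\begin{lem}\label{lem:ambient}
Suppose that $M\to G$, where $M$ need not be admissible. Then there is a $G$-set $W$ that contains the vertices of $M$, on which every amenable factor acts freely, and in which $\sigma_sv=sv$ for all but $o(n)$ edges $(v,s)$.
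\end{lem}

\begin{proof}
We first construct a $G_j$-set for each factor. For a surface factor, complete the partial injections to permutations and apply (F2). For an amenable factor, apply (F1) with $\eps\to0$ slowly. After deleting $o(n)$ edges, every component of $M_j$ embeds in the Cayley graph of $G_j$, so their union embeds in a free $G_j$-set. Add free orbits to make each of these sets countably infinite, and identify them by bijections that fix the vertices of $M$. This defines an action of the free product.
\end{proof}

Let $N$ be a $\Sigma$-graph with vertex set $V$, and give each edge $(v,s)$ a label $a(v,s)\in H$. Along a path we multiply labels from right to left, inverting them on reversed edges. The \textbf{development} $N_a$ is the $H$-set obtained from $H\times V$ by the identifications
\[(h,\sigma_sv)\sim(h\,a(v,s),v)\qquad\hbox{for all $h\in H$ and all edges $(v,s)$ of $N$}.\]
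Write $[v]$ for the class of $(e,v)$, so that $[\sigma_sv]=a(v,s)[v]$. The orbits of $N_a$ correspond to the components of $N$. The stabilizer of $[v]$ is the group of label products along closed paths at $v$. Choose one stabilizer $K$ for each orbit, let $d(K)$ be its least number of generators, and put
\[d(N,a):=\sum_K(d(K)-1).\]
Each $K$ is a quotient of the fundamental group of a component of $N$. Writing $E(N)$ for the number of edges, we therefore have
\begin{equation}\label{eq:crude}
d(N,a)\le E(N)-|V|.
\end{equation}

The inequalities in the next two lemmas have no error terms. This is essential, since each unit of rank is worth a factor of $n$.

\begin{lem}\label{lem:exact}
Suppose that $M\to G$ is admissible and has edge labels $a$ in $H$. Assume that, for each word which is trivial in $G$, the label product along that word is trivial from all but $o(n)$ starting vertices. Then by deleting $o(n)$ edges one can obtain a graph $N$ with
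\[d(N,a)\le\rho(N)-n.\]
\end{lem}

\begin{proof}
For each $j$ we find $N_j$, together with a set of $\rho_j(N)$ of its edges, which we call essential. Every other edge of $N_j$ will have the same endpoints and label product as some path of essential edges. Discarding the other edges then does not change the development, and~\eqref{eq:crude} completes the proof.

Let $G_j$ be amenable. Use (F1) to cut $M_j$ into components of size at most $k$. In all but $o(n)$ of them, every cycle spells the identity and has trivial label product. Delete all edges of the remaining components, and let $\eps\to0$ slowly. Take the edges of a maximal forest to be essential.

Let $G_j$ be a surface group. Call a face good if it is regular and has trivial label product, and obtain $N_j$ from Lemma~\ref{lem:gather}. In each component choose a spanning tree of the dual graph, rooted at the exceptional face if there is one. Let the edges outside these trees be essential. There are $E_j-(D_j-C_j)=\rho_j(N)$ of them. For a non-root face, the edge leading to its parent occurs exactly once on its boundary. The other boundary edges are essential or lead to its children. Since the label product around the face is trivial, induction from the leaves gives the required paths.
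\end{proof}

\begin{lem}\label{lem:hull}
Suppose that every amenable factor of $H$ acts freely on $N_a$. Let $M'$ be a finite subgraph of the Schreier graph of $N_a$ that meets each orbit in a nonempty connected graph. Then $M'$ is admissible, and if it has $n'$ vertices then
\[\rho(M')-n'\le d(N,a).\]
\end{lem}

\begin{proof}
Admissibility is immediate. Both sides of the inequality are additive over orbits, so assume that there is one orbit, with stabilizer $K$. Write $b_1$ for the ordinary first Betti number.

Let $I$ be the bipartite incidence graph between the points of $N_a$ and the orbits of the factors $H_j$. It is the quotient by $K$ of the Bass--Serre tree of $H$. So $K$ is the free product of $\pi_1(I)$ and one $H_j$-stabilizer $K_O$ for each such orbit $O$. Hence
\[d(K)\ge b_1(K)=b_1(I)+\sum_Ob_1(K_O).\]

Let $I'$ be the incidence graph between the vertices of $M'$ and the components of the graphs $M'_j$. It is connected, and counting its vertices and edges gives
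\[\rho(M')-n'+1=b_1(I')+2\sum_j\gamma_j(M').\]
The natural map $I'\to I$ is injective on edges, so $b_1(I')\le b_1(I)$. Finally, let $O$ be an orbit of a surface factor $H_j$. The components of $M'_j$ in $O$ are disjoint ribbon graphs embedded in the covering surface with fundamental group $K_O$. The intersection form of that surface therefore has rank at least twice their total genus, and this rank is at most $b_1(K_O)$. Summing over $O$ completes the proof.
\end{proof}

\section{Proof of the transfer theorem and the counting formula}\label{sec:CD}

\subsection{Simulating measurable functions}

Fix a model sequence for a generating observable $\phi$. A \textbf{cylinder} is a set $C\subseteq X$ determined by $\phi^K$ for some finite $K$. In a model $(M,\bx)$, let $C^M$ be the set of vertices around which the corresponding pattern occurs. A \textbf{simulation} of a measurable set $E\subseteq X$ assigns a set of vertices $E^M$ to each model so that
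\[|E^M\triangle C^M|=\mu(E\triangle C)\,n+o(n)\qquad\hbox{for every cylinder }C.\]
Simulations exist: approximate $E$ by cylinders, improving the approximation slowly with $n$. Up to $o(n)$ vertices, they are unique and respect finite Boolean operations and translations.

A simulation $\theta^M$ of a countably-valued function $\theta$ is a function whose level sets simulate those of $\theta$. Consider an almost sure identity that involves finitely many such functions, evaluated at translates of $x$ by group elements that are themselves such functions. It holds for the simulations at all but $o(n)$ vertices. Indeed, only finitely many values occur outside a set of small measure, and for each choice of values the identity says that some Boolean combination of translates of level sets is null.

Suppose also that $\ell\ge0$ and $\ell(\theta)$ is integrable. Choose the cylinder approximations $\theta_k$ so that $\ell(\theta_k)\to\ell(\theta)$ in $L^1$. Then the average of $\ell(\theta^M)$ converges to $\int\ell(\theta)$. Hence $\ell(\theta^M)$ is uniformly integrable: its sum over any $o(n)$ vertices is $o(n)$.

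\subsection{Transfer of models}

\begin{proof}[Proof of Theorem D]
We may assume that $\fs(\phi)>-\infty$. Fix a model sequence $(\M_n)$ that attains this value. Let $\alpha$ be the cocycle of $p$. Let $i(x)\ge1$ be the position of $x$ in its fibre, for some Borel linear order on $X$. Then $(p,i)$ is injective and $\log i$ is integrable. Let $a(\cdot,s)$ and $i^M$ simulate $\alpha(s,\cdot)$ and $i$, with $|a|$ and $\log i^M$ uniformly integrable. Steps 1--4 are carried out for each $(M,\bx)\in\M_n$.

\medskip

\emph{Step 1: an almost action of $H$.} Choose measurable maps $q:Y\to X$ and $\eta:Y\to H$ such that $y=S^{\eta(y)}p(q(y))$. Use $(q,\eta)$ to identify $Y$ with a set $\bigsqcup_hU_h\times\{h\}$, where $U_h\subseteq X$. On each piece, $\nu$ corresponds to $c\mu$. By freeness, for $t\in\Sigma_H^\pm$ we have
\begin{align}
S^t(x,h)&=(T^gx,h'),&&\hbox{where }\ h'\alpha(g,x)=th,\label{eq:A}\\
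p(x)&=(T^{g_0}x,h_0),&&\hbox{where }\ h_0\,\alpha(g_0,x)=e.\label{eq:B}
\end{align}
Here $g,h'$ are measurable functions of $(t,x,h)$, and $g_0,h_0$ are measurable functions of $x$.

Let $V':=\bigsqcup_hU_h^M\times\{h\}$, where $h$ runs over a finite set that increases to $H$ slowly enough that $|V'|=n/c+o(n)$. Simulate the functions above, and put
\[\tau_t(v,h):=(\sigma_gv,h')\qquad\hbox{and}\qquad P(v):=(\sigma_{g_0}v,h_0).\]
Each measurable $E\subseteq Y$ has a counterpart in $V'$, obtained by simulating its slices. Up to $o(n)$ points, these counterparts have density $\nu(E)$, respect Boolean operations, and are moved by $\tau_t$ as the sets are moved by $S^t$. Since $S$ is a free action, a word in the $\tau_t$ fixes all but $o(n)$ points if it is trivial in $H$, and fixes $o(n)$ points otherwise.

So, after $o(n)$ edges are deleted, $(V',\tau)$ is a $\Sigma_H$-graph that converges to $H$. The counterparts of the level sets of $\psi$ give a labelling $\by$ with the local statistics of $\psi$, and the counterpart of any $E$ is a simulation of $E$. If $p$ is injective on $E\subseteq X$, then $P$ carries a simulation of $E$ to one of $pE$. Finally, the left inverse of $(p,i)$ can be simulated, so $(P,i^M)$ is defined and injective outside a set of $o(n)$ exceptional vertices.

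\medskip

\emph{Step 2: deleting edges.} Lemma~\ref{lem:ambient} places $V'$ in an $H$-set $W$ on which the amenable factors act freely. In $W$ we have
\begin{equation}\label{eq:inW}
P(\sigma_sv)=a(v,s)P(v)\qquad\hbox{and}\qquad hP(v)=(v,h),
\end{equation}
for all but $o(n)$ edges $(v,s)$ and all but $o(n)$ points $(v,h)\in V'$, respectively. Delete from $M$ the edges at which the first equation fails. Delete also all edges at exceptional vertices, and define $P$ arbitrarily at those vertices.

The labels $a$ satisfy the hypothesis of Lemma~\ref{lem:exact}, by the cocycle identity. Applying that lemma gives a graph $N\subseteq M$, with $o(n)$ fewer edges, such that
\begin{equation}\label{eq:dN}
d(N,a)\le\rho(N)-n.
\end{equation}
The first equation of~\eqref{eq:inW} holds on \emph{every} edge of $N$. So $h[v]\mapsto hP(v)$ is a well-defined equivariant map $N_a\to W$. It follows that the amenable factors of $H$ act freely on $N_a$. It also follows that
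\begin{equation}\label{eq:inj}
v\mapsto([v],i^M(v))\quad\hbox{is injective},
\end{equation}
since each exceptional vertex is isolated in $N$ and so has an orbit to itself.

\medskip

\emph{Step 3: redrawing the model.} Define $J:V'\to N_a$ by $J(v,h):=h[v]$. By the second equation of~\eqref{eq:inW}, $J$ is injective outside $o(n)$ points. For each $g\in G$, the cocycle identity gives $[\sigma_gv]=\alpha(g,\cdot)^M(v)\,[v]$ at all but $o(n)$ vertices. So~\eqref{eq:A} and~\eqref{eq:B} give
\begin{equation}\label{eq:J}
J(\tau_tw)=tJ(w)\qquad\hbox{and}\qquad J(P(v))=[v],
\end{equation}
again with $o(n)$ exceptions.

Fix a geodesic word for each element of $H$. For each edge $(v,s)$ of $N$, draw in $N_a$ the path from $[v]$ to $[\sigma_sv]$ that reads the word for $a(v,s)$. Consider the subgraph of the Schreier graph induced on $J(V')$, the points $[v]$, and the vertices of these paths. Let $M'$ be the union of its components that contain a point $[v]$, and let $n'$ be its number of vertices. It meets each orbit in a nonempty connected graph. By Lemma~\ref{lem:hull} and~\eqref{eq:dN}, it is admissible and
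\begin{equation}\label{eq:key}
\rho(M')-n'\le\rho(N)-n.
\end{equation}

By~\eqref{eq:J}, all but $o(n)$ of the drawn paths lie in $J(V')$. The others have total length $o(n)$, because $|a|$ is uniformly integrable. Also by~\eqref{eq:J}, all but $o(n)$ points $J(v,h)$ are joined to $[v]$ inside $J(V')$. Thus $J$ identifies $(V',\tau)$ with $M'$, up to $o(n)$ vertices and edges. Transport $\by$ along $J$ and extend it arbitrarily. Then $n'=n/c+o(n)$, and the pairs $(M',\by)$, with any numbering of their vertices, are arbitrarily good models for $\psi$ as $n\to\infty$.

\medskip

\emph{Step 4: recovering $(N,\bx)$.} Define the \textbf{code} of a vertex $v$ to be
\[\kappa(v):=\Big(i^M(v),\ \bx(v),\ \big(a(v,s),\,i^M(\sigma_sv)\big)_{s\in\Sigma}\Big),\]
with a blank entry when $(v,s)$ is not an edge of $N$. Let $\E:=\{([v],\kappa(v)):v\in[n]\}$. By~\eqref{eq:inj}, $\E$ is in bijection with $[n]$. Given $M'$, $\E$ and this bijection, we can recover $(N,\bx)$. Indeed, to find $\sigma_sv$ we follow the word for $a(v,s)$ from $[v]$, and choose the entry of $\E$ at the endpoint that has the stated index.

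We claim that only $\rme^{o(n)}$ sets $\E$ can occur with a given $(M',\by)$. Define the size $\|\kappa\|$ of a code to be $1$, plus the lengths of its group elements, plus the logarithms of its indices. The number of codes of size at most $t$ grows at most exponentially in $t$, and $\|\kappa(v)\|$ is uniformly integrable.

Points of $X$ have codes defined in the same way, and $p$ is injective on the set of points with a given code $\kappa$. Let $Y_\kappa$ be the image of that set. By Step 1 and~\eqref{eq:J}, the set $\{w:(w,\kappa)\in\E\}$ simulates $Y_\kappa$ in $(M',\by)$. Given $\eps>0$, choose a large finite set of codes, and approximate the corresponding sets $Y_\kappa$ closely by cylinders. This produces a set $\E_0$ that depends only on $(M',\by)$, such that the codes in $\E\triangle\E_0$ have total size at most $\eps n$ for large $n$. For any $\lambda>0$, the number of possible differences is at most
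\[\rme^{\lambda\eps n}\prod_\kappa\big(1+\rme^{-\lambda\|\kappa\|}\big)^{n'}\le\exp\Big(\lambda\eps n+n'\sum_\kappa\rme^{-\lambda\|\kappa\|}\Big).\]
Take $\lambda=\eps^{-1/2}$ and let $\eps\to0$. This proves the claim.

\medskip

\emph{Step 5: comparing weights.} Let $\N_n$ be the set of pairs $(N,\bx)$ obtained from $\M_n$. By Lemma~\ref{lem:restore},
\[\wt(\N_n)\ge\rme^{-o(n)}\wt(\M_n).\]
For each member of $\N_n$, fix one model that produced it, and hence one triple $(M',\by,\E)$. At the cost of a polynomial factor in the weight, we may assume that $n'$ and $r:=\rho(N)-n$ are constant on $\N_n$. By~\eqref{eq:rankasymp}, $r=b(G)n+o(n)$. Let $\M'$ be the set of models on $[n']$ obtained by numbering the vertices of the pairs $(M',\by)$ in all possible ways.

A member of $\N_n$, together with a numbering of its graph $M'$, yields a member of $\M'$, a set $\E$, and a bijection $[n]\to\E$. These data determine the member of $\N_n$, by Step 4. They also determine the numbering: they give the numbers of the points $[v]$, and every vertex of $M'$ is reached from such a point by reading a word. Therefore
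\[|\N_n|\,n'!\le|\M'|\,\rme^{o(n)}\,n!.\]
Now~\eqref{eq:key} and Stirling's formula give
\[\wt(\M')\ge\rme^{-o(n)}|\N_n|\,\frac{n'!}{n!}\Big(\frac\rme{n'}\Big)^{n'+r}\ge\rme^{-o(n)}\,\wt(\N_n)\Big(\frac n{n'}\Big)^r.\]
Take logarithms and divide by $n'$. Since $n/n'\to c$, we obtain
\[\fs(\psi)\ge c\,\big(\fs(\phi)+b(G)\log c\big).\qedhere\]
\end{proof}

\subsection{Counting along a spanning tree}

Let $(X,\mu,T)$ be a free system with an invariant spanning tree $\omega$. Let $\phi$ be a generating observable that determines which darts at $e$ belong to $\omega$. Fix $R\ge1$. The \textbf{vertex type} of $x$ is the rooted tree $B_R(e)$, with its edges labelled by letters and its vertices by $\phi(T^gx)$. If the edge $(e,s)$ lies in $\omega(x)$, its \textbf{edge type} is the labelled tree $B_R(e)\cap B_R(s)$ with that edge distinguished. It is determined by the vertex type at either end. Let $(p_\xi)$ be the probabilities of the vertex types. Let $(q_\eta)$ be those of the edge types, for all $s\in\Sigma$ together. Put
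\[L_R(\phi):=-\sum_\xi p_\xi\log p_\xi+\sum_\eta q_\eta\log q_\eta.\]

\begin{prop}\label{prop:tree}
In this situation $L_R(\phi)\to\fs(\phi)$.
\end{prop}

\begin{proof}
\emph{Step 1: $\fs(\phi)\le L_R(\phi)$ for every $R$.} Fix a model sequence. In a model $(M,\bx)$, let $\omega^M$ be the set of edges that $\bx$ assigns to the tree. We construct a spanning subgraph $N\subseteq M$ that differs from $\omega^M$ in $o(n)$ edges and satisfies
\begin{equation}\label{eq:basis}
E(N)=\rho(N)=\rho(M).
\end{equation}

For an amenable factor, $\omega^M$ has $n+o(n)$ edges in $M_j$, by~\eqref{eq:cost}. It has $o(n)$ cycles of each fixed length. So, by (F1), deleting $o(n)$ of these edges leaves a forest. Extend this to a maximal forest $N_j$ of $M_j$.

For a surface factor, $n+o(n)$ edges of $M_j$ lie outside $\omega^M$, by~\eqref{eq:cost}. In the planar Cayley graph, the duals of the edges outside $\omega$ form a graph with no finite component, because $\omega$ has no cycle. So the corresponding graph on the $n+o(n)$ faces of $M_j$ has $o(n)$ components. Take a maximal forest in it, extend that to a maximal forest of the whole dual graph, and delete the result from $M_j$. The remaining graph $N_j$ has one face in each component. This gives~\eqref{eq:basis}, by~\eqref{eq:Euler}.

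Since $\omega$ spans, all but $o(n)$ edges $(v,s)$ of $M$ end at the same vertex as the lexicographically first shortest path in $N$ that starts at $v$ and spells $s$. Let $N'$ consist of $N$ and these edges. Given $N$, there are $\rme^{o(n)}$ possibilities for $N'$, and they all have the rank of $N$. By Lemma~\ref{lem:restore}, the models that lead to a given $(N,\bx)$ have total weight at most $\rme^{o(n)}(\rme/n)^{E(N)}$.

It remains to count the pairs $(N,\bx)$. Give their vertices and edges the types seen in the universal cover of $N$. There are polynomially many possible lists of frequencies $(p'_\xi,q'_\eta)$, and they converge to $(p_\xi,q_\eta)$. Given the frequencies, the vertex types can be assigned in at most $\exp(-n\sum p'_\xi\log p'_\xi)$ ways. This determines $\bx$ and the edge type at each dart. The edges can then be placed in at most
\begin{equation}\label{eq:match}
\prod_\eta(nq'_\eta)!=(n/\rme)^{E(N)}\exp\Big(n\sum_\eta q_\eta\log q_\eta+o(n)\Big)
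\end{equation}
ways. So the total weight is at most $\rme^{nL_R(\phi)+o(n)}$.

\medskip

\emph{Step 2: $\fs(\phi)\ge L:=\limsup_RL_R(\phi)$.} We may assume that $L>-\infty$. Fix $R$, and assign vertex types to $[n]$ so that each type $\xi$ with $p_\xi>0$ occurs $np_\xi+O(1)$ times and no other type occurs. By invariance of $\mu$, each edge type $\eta$ is then called for by $nq_\eta+O(1)$ outgoing darts and by $nq_\eta+O(1)$ incoming darts. Choose a uniformly random maximal matching between them.

The expected number of cycles of length at most $2R+1$ is $O(1)$. So, for at least half of the choices, all but $o(n)$ vertices are far from such cycles and from unmatched darts. At these vertices the labelled $R$-ball equals the assigned type: this follows by induction on the radius, since adjacent types agree on their overlap. Hence each resulting labelled graph $(N,\bx)$ arises only $\rme^{o(n)}$ times. By~\eqref{eq:match}, the sum of $(\rme/n)^{E(N)}$ over these labelled graphs is at least $\rme^{nL_R(\phi)-o(n)}$.

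Now let $R\to\infty$ slowly with $n$, along values for which $L_R(\phi)\to L$. We obtain families of graphs $(N,\bx)$ that converge locally to the $\phi$-labelled tree $\omega$. Define $\sigma'_sv$ by following a shortest path from $v$ that spells $s$. Since $\omega$ spans, after $o(n)$ deletions these maps form a $\Sigma$-graph that converges to $G$. It has the local statistics of $\phi$, and contains all but $o(n)$ edges of $N$. Place it in a $G$-set $W$ by Lemma~\ref{lem:ambient}, and delete from $N$ the $o(n)$ edges that are not edges of $W$. This decreases the sum of $(\rme/n)^{E(N)}$ over the distinct pairs $(N,\bx)$ by a factor of at most $\rme^{o(n)}$, because each deleted edge had at most $n$ possible endpoints.

Label each edge $(v,s)$ of $N$ by $a(v,s):=s$. Then $[v]\mapsto v$ extends to an equivariant map $N_a\to W$. So the points $[v]$ are distinct, and the amenable factors act freely on $N_a$. Let $M$ be the graph induced on the points $[v]$, regarded as a graph on $[n]$. It contains $N$ and all but $o(n)$ of the edges from $v$ to $\sigma'_sv$. By Lemma~\ref{lem:hull} and~\eqref{eq:crude}, it is admissible and $\rho(M)\le E(N)$. So the pairs $(M,\bx)$ form a model sequence, and $\wt(M)\ge(\rme/n)^{E(N)}$. Finally, $(M,\bx)$ determines $N$ up to $o(n)$ edges, because $\bx$ marks the tree. Hence $\fs(\phi)\ge L$.
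\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\omega$ be an invariant spanning tree over $Z$. Let $\zeta$ be the observable on $Z$ that records the coordinate at $e$ and the darts of $\omega$ at $e$. Theorem D shows that $\fs$ does not depend on the generating observable of a free system. So Corollary~\ref{cor:iid} gives
\[\fs(\zeta)=\log2\qquad\hbox{and}\qquad\fs(\phi,\zeta)=\fs(\phi)+\log2.\]
A vertex type or edge type for $\zeta$ determines its underlying subset of $G$, and $\phi$ is independent of $Z$. The chain rule for Shannon entropy therefore gives
\[L_R(\phi,\zeta)=L_R(\zeta)+F_R(\phi).\]
Let $R\to\infty$, and apply Proposition~\ref{prop:tree} to $X\times Z$ and to $Z$.
\end{proof}

\section{Further questions}

Theorem A concerns the invariant $f$. It does not decide Austin's questions about Rokhlin entropy and sofic entropy for general groups. For Bernoulli shifts over sofic groups these entropies agree, and one can ask how far Corollary~\ref{cor:Bern} extends.

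\begin{ques}
If two Bernoulli shifts over a finitely presented sofic group are integrably orbit equivalent, must they have the same base entropy? What about limit groups?
\end{ques}

The main obstacle to our method is Lemma~\ref{lem:exact}. Its proof moves the errors of a cocycle from face to face, which is possible because each edge lies on only two faces.

\begin{ques}
For surface groups, is $f$ preserved by orbit equivalences whose cocycles merely have finite Shannon entropy, as in~\cite{KL21}?
\end{ques}

Under that weaker assumption, the paths drawn in Step 3 of the proof of Theorem D could contribute far more than $o(n)$ new vertices.

\end{document}
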